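# From Basic LP Gaps to Polynomially Many Sherali–Adams Levels, for All CSPs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ghosh and Tulsiani showed that an integrality gap for the basic linear programming (LP) relaxation of any constraint satisfaction problem (CSP) persists, up to an additive $\varepsilon$, for $\Omega(\log N/\log\log N)$ levels of the Sherali–Adams hierarchy on $N$ variables. We prove that it persists for $N^{\delta}$ levels, where $\delta=\Omega(\varepsilon/\log(1/\varepsilon))$ for fixed arity and alphabet. For Boolean CSPs, this raises the size lower bound for LP extended formulations from quasi-polynomial to $2^{N^{\Omega(1)}}$.

More precisely, $t$ levels lose only $O(\log t/\log N)$ in the LP value, for every $t\ge 2^{(\log\log N)^2}$. This rate is new even for MAX-CUT, and we show that it is optimal up to a constant factor.

## 1 The Result in Context

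An instance $\Phi$ of MAX $k$-CSP$_q(f)$ applies a predicate $f:[q]^k\to\{0,1\}$ to tuples of variables, possibly shifted by constants. The goal is to satisfy the largest possible fraction $\mathrm{OPT}(\Phi)$ of the constraints. Write $\mathrm{LP}(\Phi)$ for the value of the basic LP, and $\mathrm{SA}_t(\Phi)$ for the value of level $t$ of the Sherali–Adams hierarchy. We call $\Phi$ a *$(c,s)$ gap instance* for a relaxation if the relaxation has value at least $c$ while $\mathrm{OPT}(\Phi)<s$.

The main CSP theorem of Ghosh's thesis [Gho25, Chapter 2], proved with Tulsiani [GT18], turns any $(c,s)$ gap for the basic LP into a $(c-\varepsilon,s+\varepsilon)$ gap for $\Omega(\log N/\log\log N)$ levels. Through the lifting theorems of [CLRS13, KMR17], it rules out all LP extended formulations of polynomial size. To our knowledge, it has remained the best bound that holds for every CSP. Its proof partitions each set of $t$ variables using a Euclidean embedding of dimension $t$. This costs a factor $\sqrt t$ in the loss, which stops the argument short of $\log N$ levels.

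**Comparison with bounds for MAX-CUT.** Charikar, Makarychev and Makarychev [CMM09] obtained $N^{\Omega(1)}$ levels for MAX-CUT, for Unique Games, and for problems reached from it by suitable reductions. They round local SDP solutions, which incurs a square root. For a fixed bound on the maximum cut, they reach LP value $1-\eta$ at $N^{\Omega(\eta^2)}$ levels.

In the other direction, O'Donnell and Schramm [OS21] showed that $N^\alpha$ levels refute random MAX-CUT instances of large constant degree. Hopkins, Schramm and Trevisan [HST20] showed that $N^\alpha$ levels beat the ratio $1/2$ on all graphs, by a margin of $\exp(-O(1/\alpha^3))$. A theorem for all CSPs therefore cannot have an exponent independent of $\varepsilon$.

**Other related work.** For predicates supporting a pairwise uniform distribution, gaps are known for $\Omega(N)$ levels [BGMT12], and recently for SDP formulations of size $\exp(\widetilde\Omega(N))$ [KL26]. Those arguments depend on pairwise uniformity. The basic LP has also been shown to govern streaming approximation of CSPs (see [STV26] and its references).

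### Our results

Logarithms are to base 2, and $\log^*$ is the iterated logarithm. An instance is *built from* $\Phi_0$ if each of its constraints is a constraint of $\Phi_0$ with the variables renamed injectively. In particular, it is an instance of the same CSP.

**Theorem 1.1.** *There is an absolute constant $A$ with the following property. Let $k,q\ge2$ and $0<\varepsilon<1/2$. Let $\Phi_0$ be a $(c,s)$ gap instance for the basic LP, of arity at most $k$ over $[q]$. For every sufficiently large $N$, there is an instance $\Phi$ on $N$ variables, built from $\Phi_0$, such that $\mathrm{OPT}(\Phi)<s+\varepsilon$ and, for all $t\ge k$,*
$$\mathrm{SA}_t(\Phi)\ \ge\ c-Ak\log(kq/\varepsilon)\cdot\frac{\log t+\log^*N\cdot\log\log N}{\log N}.$$
*In particular, $\mathrm{SA}_t(\Phi)>c-\varepsilon$ for $t=\lfloor N^\delta\rfloor$, where $\delta=\varepsilon/(2Ak\log(kq/\varepsilon))$.*

The exponent $\delta$ does not depend on the predicate or on $\Phi_0$. Two consequences follow as in [Gho25].

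**Corollary 1.2.** *Suppose the basic LP has a $(c,s)$ gap for a predicate $f:\{0,1\}^k\to\{0,1\}$, and let $0<\varepsilon<1/2$. There is $\delta'=\Omega(\varepsilon/(k\log(k/\varepsilon)))$ such that, for infinitely many $N$, no LP extended formulation of size at most $2^{N^{\delta'}}$ achieves a $(c-\varepsilon,s+\varepsilon)$-approximation on $N$ variables.*

**Corollary 1.3.** *Suppose $f:\{0,1\}^k\to\{0,1\}$ has a vanishing measure for LPs in the sense of Khot, Tulsiani and Worah [KTW14], and let $0<\varepsilon<1/2$. For all large $N$, some instance on $N$ variables has Sherali–Adams value at least $1-\varepsilon$ at level $N^{\Omega(\varepsilon/(k\log(k/\varepsilon)))}$, although every assignment has value within $\varepsilon$ of $\mathbb E[f]$.*

Our second theorem shows that the loss in Theorem 1.1 has the right order.

**Theorem 1.4.** *Let $G$ be a MAX-CUT instance on $N$ vertices, and let $3\le t\le N$. If $\mathrm{SA}_t(G)\ge1-\eta$, then*
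$$\mathrm{OPT}(G)\ge1-40\sqrt{\eta\log N/\log t}.$$

Taking $t=N^\alpha$ shows that subexponential LPs have a $1-O_\alpha(\sqrt\eta)$ guarantee, which answers a question raised in [HST20].

**Corollary 1.5.** *Fix $s\in(1/2,1)$. For large $N$ and $2^{\log^*N\cdot\log\log N}\le t\le N$, the maximum of $\mathrm{SA}_t(G)$ over $N$-vertex graphs with $\mathrm{OPT}(G)\le s$ is $1-\Theta_s(\log t/\log N)$.*

Thus the number of levels needed to separate $1-\eta$ from $s$ is $N^{\Theta(\eta)}$. For $t$ below the stated range, our two bounds differ by a factor $O(\log^*N\cdot\log\log N)$, and we do not close this gap.

## 2 Preliminaries on CSPs and Their Relaxations

### 2.1 Constraint satisfaction problems

We work in slightly greater generality than above. An instance is a multiset of constraints. A constraint $C$ has a set $S_C$ of between $1$ and $k$ variables, and a payoff $f_C:[q]^{S_C}\to[0,1]$. The value of an assignment is its average payoff. The *incidence graph* has a vertex for each variable and each constraint, and joins $C$ to the members of $S_C$.

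### 2.2 The LP relaxations

A solution of the *basic LP* gives a distribution on $[q]$ for each variable and a distribution on $[q]^{S_C}$ for each constraint $C$. The marginals of the latter must agree with the former.

A family of distributions $(\mathcal D_S)_{|S|\le t}$ is *consistent* if $\mathcal D_T$ is the marginal of $\mathcal D_S$ whenever $T\subseteq S$. A *level-$t$ Sherali–Adams solution* is a consistent family with each $\mathcal D_S$ on $[q]^S$. Both relaxations maximize the average over $C$ of the expected payoff.

### Proof overview and techniques

**The gap instance.** We use the random blow-up of $\Phi_0$ from [GT18], with part sizes proportional to degrees. Its small subgraphs can be dismantled by deleting leaves and *threads*, which are paths of length $L=\Theta(\log N)$ whose interior vertices have degree two. This structure is also behind [ABLT06, CMM09].

**Noisy propagation.** On a tree, a basic LP solution can be propagated from vertex to vertex. As in [dlVKM07, KTW14], we add noise $\mu$ on each edge. The resulting density behaves correctly when a leaf is deleted. When a thread is deleted, however, a correlation of order $(1-\mu)^L$ survives between its ends.

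**Exact cancellation.** We remove this correlation by an inclusion–exclusion sum over a fixed family of paths, called *windows*. Every thread has a window near its middle, and toggling that window pairs off the unwanted terms. Each correction has mean zero at both ends of its window, so leaves can still be deleted. The sum is in the spirit of the cluster method of Goulden and Jackson [GJ79]. Consistency then follows from a closure argument of the kind used in [BGMT12, KMOW17].

**Positivity.** The corrections have both signs. Each has relative size about $e^{-\Omega(\mu L)}$, and a set of $t$ variables sees only $\mathrm{poly}(tL)$ windows. So $\mu\approx\log t/L$ suffices, provided that few windows overlap along any path. We arrange this by deterministic symmetry breaking [CV86, Lin92], which is the source of the $\log^*$ term.

## 3 Sparse Graphs

The length of a path or cycle is its number of edges. Subgraphs need not be induced.

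**Definition 3.1.** Let $L\ge2$ be an integer. A graph is *$(L,M)$-sparse* if its girth exceeds $12L$ and every subgraph with $e\le M$ edges has at least $(1-\frac1{6L})e$ vertices. A *thread* of a subgraph $H$ is a path of length $L$ in $H$ whose interior vertices have degree two in $H$.

### 3.1 Closures

**Lemma 3.2.** *Let $G$ be $(L,M)$-sparse, with $t\ge2$ and $12Lt\le M$. Each vertex set $S$ with $|S|\le t$ can be assigned a subgraph $\mathrm{cl}(S)$ containing $S$ so that:*

1. *$\mathrm{cl}(S)$ has at most $7Lt$ vertices.*
2. *If $T\subseteq S$, then $\mathrm{cl}(T)$ is obtained from $\mathrm{cl}(S)$ by repeatedly deleting a vertex of degree at most one or the interior of a thread.*
3. *$\mathrm{cl}(\emptyset)$ is empty, and $\mathrm{cl}(\{u,v\})$ is the edge $uv$ whenever $u$ and $v$ are adjacent.*

**Proof.** Call a subgraph $H$ containing $S$ *$S$-irreducible* if every vertex outside $S$ has degree at least two, and every thread has an interior vertex in $S$.

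We first show that an $S$-irreducible $H$ with $e\le M$ edges has $e\le6L|S|$. Let $U$ consist of $S$ and the vertices of degree at least three. Every component meets $U$, since otherwise it would be a long cycle and would contain a thread avoiding $S$. So the edges split into $b$ paths or cycles with their ends in $U$ and their interiors outside $U$. By irreducibility and the girth bound, each has length less than $L$. Hence $b\ge e/L$. Counting degrees gives $2b\ge3(|U|-|S|)$. Therefore
$$\frac e{6L}\ \ge\ e-|V(H)|\ =\ b-|U|\ \ge\ \frac b3-|S|\ \ge\ \frac e{3L}-|S|,$$
which proves the bound.

Next we record an observation.

$(*)$ *If $H_1\subseteq H$ is $S$-irreducible and $\theta$ is a thread of $H$ whose interior avoids $S$, then $H_1$ contains no interior vertex of $\theta$.*

Indeed, such a vertex would have both of its edges in $H_1$. Continuing along $\theta$, we would find that $\theta$ is a thread of $H_1$.

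By $(*)$, the union of two $S$-irreducible subgraphs is $S$-irreducible. If each has at most $M$ edges, the union has at most $12L|S|\le M$ edges. So there is a unique maximal $S$-irreducible subgraph with at most $M$ edges, and we call it $\mathrm{cl}(S)$. It has at most $6L|S|$ edges. Its vertices outside $S$ have degree at least two, so item 1 follows.

For item 2, adding the vertices of $S$ to $\mathrm{cl}(T)$ gives an $S$-irreducible graph. Thus $\mathrm{cl}(T)\subseteq\mathrm{cl}(S)$. Starting from $\mathrm{cl}(S)$, perform deletions of the two stated kinds that avoid $T$, for as long as possible. By $(*)$ and the degree condition, none of them touches $\mathrm{cl}(T)$. The final graph is $T$-irreducible, so it equals $\mathrm{cl}(T)$.

For item 3, $\mathrm{cl}(\emptyset)$ has no edges and no isolated vertices. The graph $\mathrm{cl}(\{u,v\})$ contains $uv$ and has at most $12L$ edges, so it is a forest. Only $u$ and $v$ can have degree below two, so it is that edge. ∎

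### 3.2 Properties of random instances

Let $\Phi_0$ have $m_0$ constraints. Let its variable $i$ occur in $d_i$ of them, and discard variables with $d_i=0$. Put $d=\sum_id_i\le km_0$.

> **The random instance $\Phi'$.** Given $N$ and an integer $\gamma\ge1$, let $\nu=\lfloor N/d\rfloor$. Among $N$ variables, choose disjoint sets $X_i$ of size $\nu d_i$. Generate $m=\gamma N$ constraints independently. For each, pick a uniform constraint of $\Phi_0$ and replace each of its variables $i$ by an independent uniform element of $X_i$.

Below, $\Phi_0$ and $\gamma$ are fixed while $N\to\infty$. Set
$$\Delta=8\gamma k^2,\qquad L=\Big\lfloor\frac{\ln\nu}{48\ln\Delta}\Big\rfloor,\qquad M=\nu^{1/8}.$$

**Lemma 3.3.** *With probability $1-o(1)$, deleting at most $N^{1/3}$ constraints from $\Phi'$ makes its incidence graph $(L,M)$-sparse.*

**Proof.** Number the variable positions within each constraint of $\Phi_0$. A random constraint has a given variable in a given position with probability at most $1/(\nu m_0)$. For large $N$ this is at most $2\gamma k/m$. Conditional on the chosen constraint of $\Phi_0$, the positions are independent, and each takes any given value with probability at most $1/\nu$.

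Fix a connected bipartite graph with $e$ edges and a spanning tree rooted at a variable vertex. Suppose that $b\ge1$ edges lie outside the tree. We bound the expected number of copies of this graph.

There are at most $k^e$ ways to assign positions to the edges. Each non-tree edge contributes a factor at most $1/\nu$. Now sum over the images of the vertices, from the leaves of the tree upward. Each constraint vertex, together with its children, contributes at most $m/(\nu m_0)\le2\gamma k$. The root has $N$ choices. So the expectation is at most $N(2\gamma k^2)^e\nu^{-b}$.

The graph has at most $e$ vertices. For given $e$ and $b$, there are therefore at most $4^e$ rooted trees and at most $e^{2b}$ choices of the other edges. The expected number of connected subgraphs with these parameters is thus at most
$$N\Delta^e(e^2/\nu)^b.\tag{1}$$

If a subgraph with at most $M$ edges has too few vertices for Definition 3.1, then so does one of its components. That component satisfies $b-1>e/(6L)$. Hence $b\ge2$ and $\Delta^e\le\nu^{(b-1)/8}$. Also $e^2/\nu\le\nu^{-3/4}$. By (1), the expected number of such components is at most
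$$NM\sum_{b\ge2}\nu^{(b-1)/8-3b/4}=O(N\nu^{-5/4})=o(1).$$

Taking $b=1$ in (1), the expected number of cycles of length at most $12L$ is $O(L^3\nu^{1/4})=o(N^{1/3})$. Apply Markov's inequality, and delete one constraint from each such cycle. ∎

## 4 Local Distributions from Cancellation along Threads

An *edge model with bound $B\ge1$* on a graph $G$ consists of the following data.

- Each vertex $v$ has a finite set $\Omega_v$ and a fully supported distribution $\pi_v$ on it.
- Each edge $e=uv$ has a function $K_e:\Omega_u\times\Omega_v\to[0,B]$. Its average over either argument equals $1$, for every value of the other argument.

In this section, averages and densities are taken with respect to independent $x_v\sim\pi_v$. We write $\mathbb E_U$ for the average over the variables indexed by $U$.

**Theorem 4.1.** *There is an absolute constant $a$ with the following property. Let $G$ be an $(L,M)$-sparse graph on $n\ge2$ vertices, carrying an edge model with bound $B$. Suppose that $t\ge2$, $12Lt\le M$, $0<\mu\le1/2$, and*
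$$\mu L\ \ge\ a\big(\log(Lt)+\log^*n\cdot\log(B/\mu)\big).$$
*Then there is a consistent family $(\mathcal D_S)_{|S|\le t}$, with $\mathcal D_S$ on $\prod_{v\in S}\Omega_v$, such that $\mathcal D_{\{u,v\}}$ has density $\mu+(1-\mu)K_e$ for every edge $e=uv$.*

We use the following theorem on distributed algorithms.

**Fact 4.2** ([CV86, Lin92])**.** *There are an integer $R=O(\log^*n)$, $R\ge1$, and a rule that selects a maximal independent set in every graph of maximum degree at most two whose vertices have distinct labels from $\{1,\dots,n\}$. The decision at a vertex depends only on the labelled ball of radius $R$ around it.*

Put $p=1-\mu$, $\ell=2\lfloor L/8\rfloor$ and $w=9R$. For $a$ large enough, the hypothesis of Theorem 4.1 gives $\max(4R,L/5)\le\ell\le L/4$, and hence
$$(7Lt)^2\,(2B/\mu)^{4w}\,e^{-\mu\ell/2}\le\tfrac14.\tag{2}$$

### 4.1 Windows

**Lemma 4.3.** *There is a family $\mathcal W$ of paths of length $\ell$ in $G$, called windows, such that:*

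1. *Every path of length $2\ell$ contains a window.*
2. *Every path of length at most $2\ell$ contains at most $w$ windows.*

**Proof.** We use the standard iteration of Fact 4.2 at doubling scales. Label the vertices of $G$ by $1,\dots,n$. For a path $P$ in $G$, let $I_0(P)=V(P)$. Given $I_{j-1}(P)$, join two of its vertices when their distance along $P$ is less than $2^j$. Let $I_j(P)$ be the maximal independent set that the rule selects in this graph.

Induction on $j$ gives three properties.

- Distinct vertices of $I_j(P)$ are at distance at least $2^j$. So the graph used at the next step has maximum degree at most two, as required.
- Every vertex of $P$ is within distance $\sum_{i=1}^j2^i<2^{j+1}$ of $I_j(P)$.
- Membership of $v$ in $I_j(P)$ depends only on the labelled ball in $P$ of radius $\sum_{i=1}^jR2^i<R2^{j+1}$ around $v$.

Let $j\ge0$ be the largest integer with $R2^{j+1}\le\ell/2$. Declare a path $W$ of length $\ell$ to be a window if its midpoint lies in $I_j(W)$. By the third property, a subpath of $P$ of length $\ell$ is a window exactly when its midpoint lies in $I_j(P)$.

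If $P$ has length $2\ell$, some vertex of $I_j(P)$ lies within distance $\ell/2$ of its midpoint. This proves item 1. For item 2, the midpoints of the windows in $P$ lie in a stretch of length at most $\ell$. They are at least $2^j>\ell/(8R)$ apart, so there are at most $8R+1\le w$ of them. ∎

### 4.2 The corrected densities

For an edge $e$, define
$$h_e=K_e-1,\qquad \kappa_e=\mu+pK_e=1+ph_e.$$
The function $h_e$ has mean zero in each argument. Also $|h_e|\le B$ and $\kappa_e\ge\mu$.

For a path $\sigma$ of length $|\sigma|\ge1$ with interior vertex set $\sigma^\circ$, define a function of its two endpoint variables by
$$g_\sigma=\frac{\mathbb E_{\sigma^\circ}\prod_{e\in\sigma}pK_e}{\mathbb E_{\sigma^\circ}\prod_{e\in\sigma}\kappa_e}.$$
Bound the first edge factor in the numerator above by $pB$, and the first in the denominator below by $\mu$. Averaging the interior vertices in order then gives
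$$0\le g_\sigma\le p^{|\sigma|}B/\mu.\tag{3}$$

Let $H$ be a subgraph of $G$. A set $\Gamma$ of windows contained in $H$ is *admissible* if their union $\bigcup\Gamma$ has maximum degree at most two. The empty set is admissible. The union is then a disjoint union of paths and cycles.

The first and last edges of the windows in $\Gamma$ are the *keys* of $\Gamma$. The remaining edges of $\bigcup\Gamma$ form vertex-disjoint maximal paths, the *segments* of $\Gamma$. A segment that shares an edge with a window of $\Gamma$ is confined between the two end edges of that window. So every segment has length less than $\ell$, and each of its endpoints is incident to a key.

Define
$$F_\Gamma^H=(-1)^{|\Gamma|}\prod_{e\in H\setminus\bigcup\Gamma}\kappa_e\ \prod_{e\text{ key}}ph_e\ \prod_{\sigma\text{ segment}}\Big(g_\sigma\prod_{e\in\sigma}\kappa_e\Big),\qquad D_H=\sum_{\Gamma\text{ admissible}}F^H_\Gamma .$$
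The term $\Gamma=\emptyset$ is the noisy propagation density $\prod_{e\in H}\kappa_e$.

### 4.3 Deleting leaves and threads

**Lemma 4.4.** *If $v$ has degree at most one in $H$, then $\mathbb E_vD_H=D_{H-v}$.*

**Proof.** This is clear if $v$ is isolated. Otherwise let $e$ be the edge at $v$. If $e\in\bigcup\Gamma$, then $e$ is a key and $v$ lies on no segment. The only factor of $F_\Gamma^H$ involving $x_v$ is then $ph_e$, which averages to zero.

The remaining sets $\Gamma$ are exactly those admissible in $H-v$. For them, the only factor involving $x_v$ is $\kappa_e$, which averages to one. ∎

**Lemma 4.5.** *If $\theta$ is a thread of $H$ with interior $\theta^\circ$, then $\mathbb E_{\theta^\circ}D_H=D_{H-\theta^\circ}$.*

**Proof.** Let $\tau$ be the subpath obtained by removing $\ell$ edges from each end of $\theta$. Its length is at least $2\ell$, so it contains a window $W_0$.

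*Step 1: simplify the segments inside $\theta$.* For every segment $\sigma\subseteq\theta$ of $\Gamma$, replace the factor $g_\sigma\prod_{e\in\sigma}\kappa_e$ in $F^H_\Gamma$ by $\prod_{e\in\sigma}pK_e$. Call the result $\widetilde F_\Gamma$. The vertices of $\sigma^\circ$ belong to $\theta^\circ$ and occur in no other factor. By the definition of $g_\sigma$, the two expressions have the same average over $\sigma^\circ$. Hence
$$\mathbb E_{\theta^\circ}F_\Gamma^H=\mathbb E_{\theta^\circ}\widetilde F_\Gamma.$$

*Step 2: separate the middle.* A segment not contained in $\theta$ has no vertex on $\tau$, because it has length less than $\ell$. We may therefore write
$$\widetilde F_\Gamma=(-1)^{|\Gamma|}A_\Gamma\prod_{e\in\tau}(c_e+ph_e),\qquad
c_e=\begin{cases}1&\text{if }e\notin\bigcup\Gamma,\\ p&\text{if }e\text{ lies in a segment},\\0&\text{if }e\text{ is a key}.\end{cases}$$
Here $A_\Gamma$ collects the factors of the edges outside $\tau$, and the factors $g_\sigma$ of the segments not contained in $\theta$. It does not depend on the variables in the interior $\tau^\circ$.

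Expand the product over $\tau$. Suppose a term uses $h_e$ for some, but not all, edges of $\tau$. Then some vertex of $\tau^\circ$ occurs in exactly one factor $h_e$, and the term averages to zero. Thus
$$\mathbb E_{\tau^\circ}\widetilde F_\Gamma=(-1)^{|\Gamma|}A_\Gamma\Big(\prod_{e\in\tau}c_e+\mathbb E_{\tau^\circ}\prod_{e\in\tau}ph_e\Big).\tag{4}$$

*Step 3: cancel.* The map $\Gamma\mapsto\Gamma\triangle\{W_0\}$ preserves admissibility, since all vertices of $W_0$ have degree two in $H$. It changes the status (key, segment edge, or neither) only of edges in $\tau$. Segments not contained in $\theta$ are vertex-disjoint from $\tau$ both before and after the map, so they are unchanged. Hence the map preserves $A_\Gamma$ and reverses the sign $(-1)^{|\Gamma|}$. The second terms in (4) therefore sum to zero.

*Step 4: identify what remains.* A window that has an edge in $\tau$ has an end edge in $\tau$, since it is too short to contain $\tau$. So $\prod_{e\in\tau}c_e$ equals one when $\bigcup\Gamma$ has no edge in $\tau$, and zero otherwise.

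The surviving sets $\Gamma$ are exactly those admissible in $H'=H-\tau^\circ$. For them, $(-1)^{|\Gamma|}A_\Gamma$ is the term $F_\Gamma^{H'}$ after the replacements of Step 1. Undoing those replacements gives
$$\mathbb E_{\theta^\circ}D_H=\mathbb E_{\theta^\circ\setminus\tau^\circ}D_{H'}.$$
In $H'$, the vertices of $\theta^\circ\setminus\tau^\circ$ form two pendant paths. We remove them one leaf at a time using Lemma 4.4. ∎

### 4.4 Positivity

**Lemma 4.6.** *If $H$ has at most $7Lt$ vertices, then $D_H>0$ everywhere.*

**Proof.** The ratio $|F_\Gamma^H|/F_\emptyset^H$ is a product over the components $Z$ of $\bigcup\Gamma$. Suppose $Z$ is the union of $j$ windows of $\Gamma$. Then it has at most $2j$ keys and at most $2j$ segments. Each key contributes $p|h_e|/\kappa_e\le pB/\mu$. Together with (3), this shows that $Z$ contributes at most
$$p^{|Z|}(B/\mu)^{4j}.$$

Now fix a path or cycle $Z$ in $H$ of length $|Z|\ge\ell$. Put $i=\lceil|Z|/\ell\rceil$, so that $|Z|\ge i\ell/2$. We can choose $i$ subpaths of $Z$, each of length at most $2\ell$, so that every window in $Z$ lies in one of them. By Lemma 4.3, $Z$ contains at most $wi$ windows. Summing over all sets of windows with union $Z$, the total contribution is at most
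$$z(Z):=p^{|Z|}\big(1+(B/\mu)^4\big)^{wi}\ \le\ \big(e^{-\mu\ell/2}(2B/\mu)^{4w}\big)^i.$$

The girth exceeds $2\ell$, so two vertices are joined by at most one path of length at most $\ell$. Hence $Z$ is determined by listing every $\ell$-th vertex along it, together with the last one. For a given $i$, there are at most $(7Lt)^{i+1}\le(7Lt)^{2i}$ choices of $Z$. By (2),
$$\sum_Zz(Z)\le\sum_{i\ge1}4^{-i}=\tfrac13.$$

Each admissible $\Gamma$ is specified by the components of its union and by its windows in each component. Therefore
$$\sum_{\Gamma\ne\emptyset}\frac{|F^H_\Gamma|}{F^H_\emptyset}\ \le\ \prod_Z(1+z(Z))-1\ \le\ e^{1/3}-1\ <\ 1.$$
Since $F_\emptyset^H>0$, the lemma follows. ∎

**Proof of Theorem 4.1.** By Lemma 3.2(1) and Lemma 4.6, $D_{\mathrm{cl}(S)}$ is positive. By Lemma 3.2(2) and Lemmas 4.4 and 4.5, averaging it over the vertices outside $\mathrm{cl}(T)$ gives $D_{\mathrm{cl}(T)}$, for every $T\subseteq S$. The case $T=\emptyset$ shows that it has mean one, so it is a probability density.

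Let $\mathcal D_S$ be its marginal on $S$. The same identity shows that the family is consistent. Finally, a single edge $e$ contains no window, so Lemma 3.2(3) gives the density $\kappa_e$ on its endpoints. ∎

## 5 The Sherali–Adams Integrality Gaps

### 5.1 Gaps from the basic LP

Let $\Phi'$ be the random instance of Section 3.2, with $\gamma=\lceil2(1+\ln q)/\varepsilon^2\rceil$.

#### Soundness

The first lemma follows the argument of [GT18].

**Lemma 5.1.** *Suppose that all assignments to $\Phi_0$ have values in an interval $I$. With probability $1-o(1)$, every assignment to $\Phi'$ has value within $\varepsilon/2$ of $I$, and $\mathrm{LP}(\Phi')\ge \mathrm{LP}(\Phi_0)-N^{-1/3}$.*

**Proof.** Fix an assignment $x$ to the $N$ variables. Give each variable $i$ of $\Phi_0$ the value of $x$ at an independent uniform element of $X_i$. The expected value of this random assignment to $\Phi_0$ lies in $I$, and it equals the expected payoff of $x$ on a random constraint of $\Phi'$. By Hoeffding's inequality and a union bound, the first assertion fails with probability at most $2q^Ne^{-\varepsilon^2\gamma N/2}\le2e^{-N}$.

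For the second assertion, take an optimal basic LP solution of $\Phi_0$. Give each variable and each constraint of $\Phi'$ the distribution of its original, and give unused variables the uniform distribution. This solution is feasible. Its value is an average of $m\ge N$ independent variables in $[0,1]$ with mean $\mathrm{LP}(\Phi_0)$, so Hoeffding's inequality applies again. ∎

#### Completeness

The next lemma holds for every sparse instance, random or not.

**Lemma 5.2.** *Suppose the incidence graph of $\Phi$ is $(L,M)$-sparse and has $n$ vertices. For $k\le t\le M/(24L)$,*
$$\mathrm{SA}_t(\Phi)\ \ge\ \mathrm{LP}(\Phi)-O\Big(k\cdot\frac{\log t+\log^*n\cdot\log(qL)}L\Big),$$
*with an absolute implied constant.*

**Proof.** Let $\mu=a'(\log t+\log^*n\cdot\log(qL))/L$, for a large absolute constant $a'$. We show that the loss is at most $2k\mu$. We may assume $\mu\le1/2$.

Take an optimal basic LP solution. In each of its distributions, replace each coordinate by a uniform symbol, independently with probability $\mu$. This gives a feasible solution $(\pi_v,\pi_C)$ of value at least $\mathrm{LP}(\Phi)-k\mu$, in which $\pi_v(y)\ge\mu/q$ for all $v$ and $y$.

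On the incidence graph, set $\Omega_v=[q]$, $\Omega_C=[q]^{S_C}$ and
$$K_{Cv}(\alpha,y)=\frac{\mathbf 1[\alpha(v)=y]}{\pi_v(y)}.$$
By feasibility, this is an edge model with bound $B=q/\mu$. Since $\mu\ge1/L$, we have $B/\mu\le qL^2$. So Theorem 4.1 applies with $t+1$ in place of $t$, once $a'$ is large enough.

Restricting the resulting family to sets of variables gives a level-$t$ solution. To evaluate it on a constraint $C$, sample $(\alpha,x)$ from $\mathcal D_{\{C\}\cup S_C}$. The edge marginals show that $\alpha\sim\pi_C$, and that $\Pr[x_v\ne\alpha(v)]\le\mu$ for each $v\in S_C$. Hence
$$\mathbb E f_C(x)\ge\mathbb E_{\alpha\sim\pi_C}f_C(\alpha)-k\mu.$$
Averaging over $C$ completes the proof. ∎

**Proof of Theorem 1.1.** Choose $\Phi'$ satisfying Lemmas 3.3 and 5.1, and let $\Phi$ be the instance left after the deletions of Lemma 3.3. These change the value of any assignment or LP solution by $O(N^{-2/3})$. For large $N$, we therefore have $\mathrm{OPT}(\Phi)<s+\varepsilon$ and $\mathrm{LP}(\Phi)\ge c-2N^{-1/3}$.

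The incidence graph has at most $(\gamma+1)N$ vertices. For large $N$,
$$L=\Omega\Big(\frac{\log N}{\log(kq/\varepsilon)}\Big),\qquad\log(qL)=O(\log\log N),\qquad \frac M{24L}\ge N^{1/10},$$
with absolute implied constants. Lemma 5.2 now gives the stated bound for $t\le N^{1/10}$. For larger $t$ the bound is trivial, provided $A\ge10$. At $t=\lfloor N^\delta\rfloor$, the loss is at most $\varepsilon/2+o(1)$. ∎

### 5.2 Resistant predicates

**Proof of Corollary 1.3.** If $f$ has a vanishing measure for LPs, then for every $\varepsilon>0$ there is an instance $\Phi_0$ with $\mathrm{LP}(\Phi_0)\ge1-\varepsilon/2$, all of whose assignments have value within $\varepsilon/2$ of $\mathbb E[f]$ ([KTW14]; see also [Gho25, Chapter 2]). Apply the construction of Theorem 1.1 to $\Phi_0$ with parameter $\varepsilon/2$. Lemma 5.1 bounds the values of assignments from both sides. ∎

### 5.3 LP extended formulations

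An LP relaxation *achieves a $(c,s)$-approximation* if its value is at most $c$ on every instance with optimum at most $s$.

**Theorem 5.3** ([KMR17, Theorem 1.2])**.** *There are constants $0<h<H$ with the following property. Suppose that level $t(n)$ of the Sherali–Adams hierarchy does not achieve a $(c,s)$-approximation for a Boolean CSP on $n$ variables. Then no LP extended formulation of size at most $n^{h\,t(n)}$ does so on $n^H$ variables.*

**Proof of Corollary 1.2.** By Theorem 1.1, the hypothesis holds for $(c-\varepsilon,s+\varepsilon)$ with $t(n)=\lfloor n^\delta\rfloor$, for all large $n$. For $N=n^H$ and large $n$, we have $n^{h\,t(n)}\ge2^{N^{\delta/H}}$. ∎

## 6 A Matching Bound for MAX-CUT

Graphs in this section may have parallel edges but no loops, and cuts are written as $x\in\{\pm1\}^V$. For a graph without isolated vertices, let $P$ be its random walk matrix and $\pi$ its stationary distribution. The matrix $Q=(I-P)/2$ is self-adjoint on $L^2(\pi)$, with spectrum in $[0,1]$. Let $\lambda$ be its largest eigenvalue.

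We first bound $\lambda$ and then apply Trevisan's recursive partitioning [Tre12]. Propagating correlations along random walks by local Cauchy–Schwarz inequalities is the method of [OS21, HST20]. We start it from a long walk, on which the triangle inequality still gives constant correlation.

**Lemma 6.1.** *Suppose $G$ has no isolated vertices and at most $N$ vertices. If $3\le t\le N$ and $\mathrm{SA}_t(G)\ge1-\eta$, then $1-\lambda\le24\eta\log N/\log t$.*

**Proof.** We may assume $0<\eta\le1/2$. Consider the walk that, at each step, stays put or moves according to $P$, each with probability $1/2$. Its *sign* is $(-1)^{\text{number of moves}}$. Run it for $j$ steps from $u\sim\pi$, ending at $v$ with sign $\xi$. Sample $(x_u,x_v)$ from the Sherali–Adams solution, and set
$$\phi(j)=\mathbb E[\xi x_ux_v]=\sum_{u,v}\pi(u)Q^j(u,v)\,\mathbb E_{\mathcal D_{\{u,v\}}}[x_ux_v].$$

For a vector $y\in\{\pm1\}^V$, we have $|(Q^jy)(u)|\le\lambda^j/\sqrt{\pi(u)}$. Choosing $y$ to match the signs of row $u$ of $Q^j$ gives
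$$\phi(j)\le\sum_u\pi(u)\sum_v|Q^j(u,v)|\le\lambda^j\sum_u\sqrt{\pi(u)}\le\lambda^j\sqrt N.\tag{5}$$

For one step, $\Pr[x_u\ne\xi x_v]\le\eta/2$. By stationarity and the triangle inequality for distributions on three vertices, this probability is at most $j\eta/2$ after $j$ steps. So $\phi(j)\ge1-j\eta$. In particular, $\phi(j_0)\ge1/2$ for $j_0=\lfloor1/(2\eta)\rfloor\ge1/(4\eta)$.

Next, put $r=t-1$ and run $r$ independent $j$-step walks from the same $u\sim\pi$. Let $v_i$ and $\xi_i$ be their endpoints and signs. Sample $x$ on $\{u,v_1,\dots,v_r\}$, and let $Y=\frac1r\sum_i\xi_ix_{v_i}$. By reversibility, two of these walks together form a stationary walk of $2j$ steps. Hence
$$\phi(j)^2=(\mathbb E[x_uY])^2\le\mathbb E[Y^2]=\frac1r+\Big(1-\frac1r\Big)\phi(2j).\tag{6}$$

Let $J$ be the largest power of two with $4^J\le2r$, so that $J\ge\frac14\log t$. We claim that $\phi(ij_0)\ge2\cdot4^{-i}$ for $i=1,2,4,\dots,J$. The case $i=1$ was shown above. If the claim holds for $i$ and $2i\le J$, then $1/r\le2\cdot4^{-2i}$, and (6) gives the claim for $2i$.

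Thus $\phi(Jj_0)\ge1/r\ge1/N$. By (5), $\lambda^{Jj_0}\ge N^{-3/2}$, and so
$$1-\lambda\le\ln\frac1\lambda\le\frac{3\ln N}{2Jj_0}\le\frac{24\eta\log N}{\log t}.\qquad∎$$

**Fact 6.2** ([Tre12, Lemma 3 of the arXiv version])**.** *There is a nonzero $y\in\{-1,0,1\}^V$ with*
$$\sum_{uv\in E}|y_u+y_v|\le2\sqrt{1-\lambda}\,\sum_u\deg(u)|y_u|.$$

In particular, among the edges meeting the support of $y$, all but a $4\sqrt{1-\lambda}$ fraction have $y_u=-y_v\ne0$.

**Proof of Theorem 1.4.** Put $\beta=24\eta\log N/\log t$. We repeat the following until no edges remain: discard isolated vertices, apply Fact 6.2, assign the vertices in the support of $y$ their signs, and delete them. Discarded vertices receive arbitrary signs.

Let $\rho_i$ be the fraction of the original edges present at the start of round $i$. The Sherali–Adams solution restricts to the remaining graph, where it has value at least $1-\eta/\rho_i$. By Lemma 6.1, that graph has $1-\lambda\le\beta/\rho_i$. The total fraction of uncut edges is therefore at most
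$$\sum_i(\rho_i-\rho_{i+1})\cdot4\sqrt{\beta/\rho_i}\ \le\ 4\sqrt\beta\int_0^1\frac{d\rho}{\sqrt\rho}\ =\ 8\sqrt\beta\ \le\ 40\sqrt{\frac{\eta\log N}{\log t}}.\qquad∎$$

**Proof of Corollary 1.5.** By Theorem 1.4, $\mathrm{OPT}(G)\le s$ implies
$$1-\mathrm{SA}_t(G)\ge\frac{(1-s)^2}{1600}\cdot\frac{\log t}{\log N}.$$
Conversely, put $\varepsilon=(s-1/2)/2$. A large complete graph has basic LP value $1$ and optimum below $s-\varepsilon$. Applying Theorem 1.1 to it gives a graph $G$ with $\mathrm{OPT}(G)<s$ and $1-\mathrm{SA}_t(G)=O_s(\log t/\log N)$ throughout the stated range of $t$. ∎
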